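\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{introconj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\Wh}{\mathbf{Wh}}
\newcommand{\Hgeo}{\mathbf H^{\mathrm{geo}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
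\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\st}{\mathrm{st}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Cosp}{Cosp}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator*{\colim}{colim}

\title[The genuine equivariant parametrized $h$-cobordism theorem]{The equivariant parametrized $h$-cobordism theorem for genuine $G$-spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group. We assemble the stable spaces of equivariant smooth $h$-cobordisms on a $G$-manifold $M$ into a genuine $G$-spectrum, and we prove that it is the fiber of the map $\Sigma^\infty_GM_+\to\bA_G(M)$ to equivariant $A$-theory. Previously this identification was known for one fixed point space at a time, without the restriction maps or the transfers. We also split the fiber sequence, and so obtain the conjecture of Malkiewich and Merling in full. The identification of the fiber uses a cobordism category and an $h$-principle, and does not assume the nonequivariant theorem.
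\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stable parametrized $h$-cobordism theorem, stated by Waldhausen and proved in full by Waldhausen, Jahren and Rognes \cite{Wal82,WJR}, identifies the stable space $\cH^\infty(M)$ of $h$-cobordisms on a compact smooth manifold with the infinite loop space of the fiber of $\Sigma^\infty M_+\to\bA(M)$. It is the main route by which algebraic $K$-theory enters the study of diffeomorphism groups.

For a finite group $G$ and a $G$-space $X$, Malkiewich and Merling constructed a genuine $G$-spectrum $\bA_G(X)$ in \cite{MM1} and a map $\Sigma^\infty_GX_+\to\bA_G(X)$ in \cite{MM2}. Let $\bH_G(X)$ be its fiber and $\Wh_G(X)$ its cofiber. The main theorem of \cite{MM2} computes, for a compact smooth $G$-manifold $M$ and a subgroup $H$,
\[ \Omega^\infty\bH_G(M)^H\simeq\prod_{(K)\le H}\cH^\infty(M^K_{hWK}). \]
It was offered as a first step toward a geometric description of $\bH_G(M)$ itself. Write $\cH^\infty_G(M)$ for the $G$-space of $h$-cobordisms on $M$, stabilized by representation discs. Its $H$-fixed points are the stable $H$-equivariant $h$-cobordisms.

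\begin{introconj}[\cite{MM2}]
There is a decomposition of $G$-spectra $\bA_G(X)\simeq\Sigma^\infty_GX_+\times\Wh_G(X)$, and the zeroth space of the $G$-spectrum $\Omega\Wh_G(X)$ is $\cH^\infty_G(X)$.
\end{introconj}

The closest result is due to Goodwillie, Igusa, Malkiewich and Merling. Building on \cite{GIMM1}, they prove in \cite{GIMM2} that the stable space of equivariant $h$-cobordisms splits into the product displayed above. They conclude that $\Omega^{\infty+1}\Wh_G(M)^G\simeq\cH^\infty_G(M)^G$ \cite[Thm.~1.3]{GIMM2}. This gives one equivalence of spaces for each subgroup, by applying the nonequivariant theorem to each factor. It does not relate the equivalences for different subgroups. To do so by that method one would need, among other things, that the nonequivariant equivalence commutes coherently with covering transfers. As for the product decomposition, Hilman and Ramzi \cite{HR} prove it for a different version of equivariant $A$-theory, which they do not compare with $\bA_G$. The introduction of \cite{GIMM2} also reports unpublished work on it by Calle, Chan, Chedalavada and Mejia.

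In this paper we prove the conjecture, and we identify the whole $G$-spectrum $\bH_G(X)$ geometrically. The following statement collects Proposition~\ref{prop:classical} and Theorems~\ref{thm:main} and~\ref{thm:split}.

\begin{mainthm}
Let $G$ be a finite group and $X$ a $G$-space.
\begin{enumerate}
\item The stable spaces of $H$-equivariant $h$-cobordisms for $H\le G$, with the operations of restricting and inducing an $h$-cobordism, form a connective genuine $G$-spectrum $\Hgeo_G(X)$. There is a fiber sequence of genuine $G$-spectra
\[ \Hgeo_G(X)\longrightarrow\Sigma^\infty_GX_+\longrightarrow\bA_G(X), \]
coherently natural for $G$-maps and for transfers along finite coverings. In particular, for a compact smooth $G$-manifold $M$ there is an equivalence of $G$-spaces
\[ \cH^\infty_G(M)\simeq\Omega^\infty\bH_G(M). \]
\item There is an equivalence $\bA_G(X)\simeq\Sigma^\infty_GX_+\times\Wh_G(X)$, natural for $G$-maps.
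\end{enumerate}
\end{mainthm}

Part (1) is the substance of the paper. Its proof uses neither \cite{WJR} nor \cite{GIMM2}. For $G=1$ it gives another proof of the smooth stable parametrized $h$-cobordism theorem, now compatible with covering transfers. Part (2) is a short adaptation of Waldhausen's stabilization argument \cite{Wal87}, included to complete the conjecture. We make $h$-cobordisms functorial by an explicit formula. We do not compare its higher coherences with those of \cite{GIMM1}, and we do not claim that for $G=1$ our equivalence is homotopic to the one in \cite{WJR}.

The idea is to realize the map $\Sigma^\infty_GX_+\to\bA_G(X)$ by a functor. The source is a cobordism category of codimension zero submanifolds, whose classifying space is computed by an $h$-principle. The target is the category of cospans of retractive spaces, whose classifying space deloops $A$-theory. After stabilizing by representations, the fiber of this functor at a cobordism $Z$ is the stable $h$-cobordism space of $Z$. These fibers vary with $Z$. However, the inclusion of $Z$ into its fiberwise suspension over $X$ factors up to homotopy through $X$. So after a second stabilization, by suspension, every fiber becomes the stable $h$-cobordism space of $X$, and the functor becomes a Kan fibration.

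Several ingredients come from earlier work. Partitions and their two stabilizations are from Waldhausen's manifold approach \cite{Wal82}, and describing them by functions follows \cite{Kra,ACGK}. The morphisms of our category of manifolds are a variant of the round bundles of \cite{GIMM1}, where the passage from manifolds to all $G$-spaces also appears. Maps from cobordism categories to $A$-theory go back to B\"okstedt and Madsen \cite{BM}, and the cospan model is that of Raptis and Steimle \cite{RS1}. In \cite{RS2} Raptis and Steimle relate the $h$-cobordism category to $\cH^\infty(M)$ and propose to connect it directly with $K$-theory. Our computation of the cobordism category is an equivariant analogue of a theorem of Genauer \cite{Gen}, by the method of \cite{GMTW}; compare \cite{GS}.

The paper is organized as follows. Section~\ref{sec:transfers} describes $G$-spectra by functors with transfers, and constructs such functors from manifolds. Section~\ref{sec:hcob} defines $\Hgeo_G$. Section~\ref{sec:map} gives the cobordism model of $\Sigma^\infty_GX_+\to\bA_G(X)$, and Section~\ref{sec:fiber} identifies its fiber. Section~\ref{sec:split} proves the splitting.

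\section{Functors with transfers}\label{sec:transfers}

We begin with a category on which all three terms of the fiber sequence are functors, and which is large enough to record their $G$-spectrum structures. An equivalence of $G$-spaces always means a weak equivalence on all fixed point spaces. Limits and colimits are homotopical.

\subsection{Spectral Mackey functors from spans}
Let $\Span$ be the $\infty$-category whose objects are $G$-spaces and whose morphisms are spans $X\leftarrow\widetilde X\to Y$, where $\widetilde X\to X$ is an equivariant covering with finite, possibly empty, fibers \cite{Bar}. Disjoint union is both the product and the coproduct. So a functor $T$ from $\Span$ to spaces that preserves finite products takes values in $E_\infty$-monoids. We call $T$ \emph{additive} if these are grouplike. Additive functors, and all natural transformations between them, lift uniquely to connective spectra \cite{GGN}.

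We regard genuine $G$-spectra as spectral Mackey functors \cite{GM1}. We use the $\infty$-categorical form of these \cite{Bar}, in place of the strictified form used in \cite{MM1,MM2}.

\begin{defn}\label{def:mackey}
For an additive functor $T$ and a $G$-space $X$, let $\bT(X)$ be the spectral Mackey functor $S\mapsto T(X\times S)$ on spans of finite $G$-sets.
\end{defn}

Thus $\Omega^\infty\bT(X)$ is the $G$-space whose diagram of fixed point spaces is $G/H\mapsto T(X\times G/H)$. The construction is natural in $T$ and in $X\in\Span$.

\begin{exmp}\label{ex:Q}
The space $\Span(*,X)$ is the space of finite $G$-sets over $X$. Let $Q(X)$ be its group completion. By the equivariant Barratt--Priddy--Quillen theorem \cite{GM2}, $\bQ(X)\simeq\Sigma^\infty_GX_+$. By the Yoneda lemma, natural transformations from $Q$ to an additive functor $T$ correspond to points of $T(*)$.
\end{exmp}

\begin{exmp}\label{ex:A}
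Let $\cR(X)$ be the $\infty$-category of retractive $G$-spaces over $X$ that are homotopy finite relative to $X$. A span acts by pullback followed by pushforward \cite{Bar}. Put $A(X)=\Omega^\infty K(\cR(X))$. The category $\cR(X\times G/H)$ consists of the homotopy finite retractive $H$-spaces over $X$, and maps of orbits act by restriction and its left adjoint. These are the categories and functors that define $\bA_G(X)$, so this is the $G$-spectrum associated with $A$.

The point $S^0\in A(*)$ gives a transformation $\eta\colon Q\to A$, which induces the map of \cite{MM2}. Indeed, that map is the inclusion of the $K$-theory of homotopy discrete retractive spaces, through which $\eta$ factors because $S^0$ is discrete. The map from $Q$ to this $K$-theory is an equivalence on finite $G$-sets \cite[\S2.3, \S3.3]{MM2}. Both associated $G$-spectra are $\Sigma^\infty_GX_+$, so both preserve colimits in $X$, and the map is an equivalence for all $X$.
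\end{exmp}

\subsection{From manifolds to spans}
From now on manifolds are smooth $G$-manifolds, and all maps, functions, subsets and isotopies are equivariant. The letter $V$ runs through the multiples $n\rho$ of the regular representation.

A ``space'' of smooth objects means the simplicial set of their smooth families, over parameter manifolds with trivial action. In a family, ``compact'' means proper over the parameter manifold, and bounds are locally uniform. Homotopy classes of maps into such a space are concordance classes of families, and a map with the concordance lifting property may be treated as a fibration \cite[\S2.4, Appendix~A]{MW}.

\begin{defn}
The objects of the simplicial category $\cM$ are the interiors of compact manifolds, whose components may have different dimensions. A morphism $N\to N'$ is a triple $(O,\pi,q)$ consisting of an open set $O\subseteq N'$, a submersion $\pi\colon O\to N$, and a smooth function $q\colon O\to[0,\infty)$, such that
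\begin{enumerate}
\item the map $(\pi,q)\colon O\to N\times[0,\infty)$ is proper, and
\item every critical point of $q$ on a fiber of $\pi$ is a nondegenerate zero.
\end{enumerate}
Its composite with $(O',\pi',q')\colon N'\to N''$ is $(\pi'^{-1}O,\ \pi\pi',\ q\pi'+q')$.
\end{defn}

The set $\widetilde N=q^{-1}(0)$ is a submanifold of $N'$ and a finite covering of $N$. Sending a morphism to $N\leftarrow\widetilde N\to N'$ takes composition to pullback, so it defines a functor $\cM\to\Span$. Open embeddings and coverings give morphisms with $q=0$. \emph{Stabilization} is the morphism $(N\times V,\mathrm{pr},|v|^2)\colon N\to N\times V$.

For a functor $T$ from $\cM$ to spaces, let $T^\cU$ be its left Kan extension to $\Span$.

\begin{prop}\label{prop:kan}
For $N\in\cM$ we have $T^\cU(N)\simeq\colim_VT(N\times V)$. The functor $T^\cU$ preserves filtered colimits of $G$-spaces.
\end{prop}

\begin{proof}
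Both assertions are preserved by colimits in $T$, so we may take $T=\cM(N_0,-)$ and $T^\cU=\Span(N_0,-)$. The second assertion holds because finite coverings of $N_0$ are homotopy finite.

For the first, we claim that $\cM(N_0,N)$ is equivalent to the space of submanifolds $\widetilde N\subseteq N$ equipped with a finite covering map to $N_0$. Given a family of these, tubular neighborhoods and partitions of unity provide germs of $\pi$ and $q$ along $\widetilde N$, extending any morphisms already given near a closed set of parameters. For a family of functions $\mu\ge0$ on $N_0$, consider the function $q/(1-(\mu\circ\pi)q)$ on the set $\{(\mu\circ\pi)q<1\}$. It defines a morphism when $\mu$ is large enough, and for every $\mu$ if we started from a morphism. So we may take $\mu=0$ near the given closed set and large away from it. This proves the claim.

It remains to see that $\colim_V\Emb(\widetilde N,N\times V)\to\Map(\widetilde N,N)$ is an equivalence for each covering $\widetilde N$. Choose a closed embedding $\kappa\colon\widetilde N\to V'$. Let $h_b\colon\widetilde N\to N\times V$ be a family of maps that is a family of embeddings over an open set $B_0$. Then $(h_b,\chi(b)\kappa)$ is a family of embeddings whenever $\chi$ is positive outside $B_0$. This gives the required relative deformation.
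\end{proof}

Every finite $G$-CW complex is equivalent to an object of $\cM$, and $Q$ and $A$ also preserve filtered colimits. So a natural transformation between any of these functors is an equivalence as soon as it is one on $\cM$.

We will also need general position with compact supports. Let $Y$ be a manifold with boundary, with a given closed embedding into a manifold $E$ of the complement of a relatively compact open set. The subscript $c$ denotes maps that agree with this embedding outside a compact set, where we identify $E$ with $E\times0$.

\begin{lem}\label{lem:gp}
The connectivity of $\Emb_c(Y,E\times n\rho)\to\Map_c(Y,E)$ tends to infinity with $n$.
\end{lem}

\begin{proof}
Let $h_b\in\Map_c(Y,E\times n\rho)$ be a smooth family over a disc $D^i$, consisting of embeddings near $\partial D^i$. Choose an embedding $\kappa$ of $Y$ in a representation $W$, with image in an affine hyperplane that misses $0$. Choose compactly supported functions $\chi_b\ge0$ on $Y$, vanishing for $b$ near $\partial D^i$, such that $h_b$ is injective and immersive on $\chi_b^{-1}(0)$. For a linear $G$-map $L\colon W\to n\rho$, add $L(\chi_b\kappa)$ to the second coordinate of $h_b$.

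A double point of the new map imposes an equation on $Lw$, where $w=\chi_b\kappa(y)-\chi_b\kappa(y')\ne0$. A nonzero tangent vector $\xi$ in the kernel of its derivative imposes one with $w=d(\chi_b\kappa)\xi\ne0$. For $w\neq0$ the linear map $L\mapsto Lw$ has rank at least $n$. So if $n>i+2\dim Y$, Sard's theorem shows that almost every $L$ gives a family of injective immersions. They are proper, hence embeddings.
\end{proof}

\section{The $G$-spectrum of $h$-cobordisms}\label{sec:hcob}

We describe an $h$-cobordism as a sublevel set. This makes it possible to push $h$-cobordisms forward by a formula that respects composition strictly.

\subsection{Partitions}
Let $t$ be the last coordinate on $N\times\R$. Call a function \emph{admissible} if it is bounded and its support meets each set $\{t\le c\}$ in a compact set.

\begin{defn}
Let $\cP(N)$ be the space of smooth functions $f\colon N\times\R\to\R$ such that $0$ is a regular value and $f-t$ is admissible. The \emph{domain} of $f$ is $Z_f=\{f\le0\}$. By adjoining a copy of $N$ at $t=-\infty$ we regard it as an object of $\cR(N)$. Let $\cH(N)\subseteq\cP(N)$ be the union of the components on which this object is zero.
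\end{defn}

The domain agrees with the standard one, $\{t\le0\}$, outside a compact set. The functions with a given domain form a convex set, and partitions of unity produce them in families. So $\cP(N)$ is equivalent to the space of closed codimension zero submanifolds that are standard outside a compact set. We will say ``by convexity'' when we pass between functions and domains in this way.

A morphism $(O,\pi,q)\colon N\to N'$ sends $f$ to the function
\begin{equation}\label{eq:push}
f'(y,t)=f(\pi(y),\,t-q(y))+q(y)\quad(y\in O),\qquad f'(y,t)=t\quad(y\notin O).
\end{equation}

\begin{lem}\label{lem:functor}
This makes $\cP$ and $\cH$ into simplicial functors on $\cM$. The retractive space $Z_{f'}$ is the image of $Z_f$ under the span $N\leftarrow\widetilde N\to N'$.
\end{lem}

\begin{proof}
Over $O$, the function $f'-t$ is the composite of $f-t$ with $\Pi(y,t)=(\pi(y),t-q(y))$. Since $(\pi,q)$ is proper, its support meets $\{t\le c\}$ in a compact subset of $O\times\R$. So $f'$ is smooth and $f'-t$ is admissible. Evaluating the derivatives of $f$ at $\Pi(y,t)$, we have
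\begin{equation}\label{eq:deriv}
\partial_tf'=\partial_tf,\qquad d_{N'}f'=\pi^*d_Nf+(1-\partial_tf)\,dq.
\end{equation}
At a critical point of $f'$, the form $dq$ therefore vanishes on the fiber of $\pi$. Hence $q=0$ and $dq=0$, and we are over a critical point of $f$ with the same value. So $f'\in\cP(N')$. Formula \eqref{eq:push} respects composition by direct substitution.

The part $\widetilde Z$ of $Z_{f'}$ over $\widetilde N$ is the pullback of $Z_f$. In the coordinate $s=t-q$, the part over $O$ is $\{q(y)\le-f(\pi(y),s)\}$. The fiberwise gradient flow of $-q$ deforms it onto $\widetilde Z$, and deforms $O$ onto $\widetilde N$. Away from a compact subset of $O$ the domain is standard. Thus $N'\cup_{\widetilde N}\widetilde Z\to Z_{f'}$ is an equivalence. In particular $\cH$ is preserved.
\end{proof}

The functor $\cH$ takes disjoint unions to products, and hence so does $\cH^\cU$. We will see in Corollary~\ref{cor:conservative} that $\cH^\cU$ is grouplike.

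\begin{defn}
Let $\Hgeo_G(X)$ be the $G$-spectrum associated with $\cH^\cU$ by Definition~\ref{def:mackey}.
\end{defn}

A $G$-invariant function on $N\times G/H\times\R$ is an $H$-invariant function on $N\times\R$. So the restrictions of $\Hgeo_G$ forget part of the symmetry. The transfers induce an $h$-cobordism up to the larger group and then push it forward.

\subsection{Comparison with the usual definition}
Let $M$ be a compact manifold with interior $N$. The usual $h$-cobordism space of $M$ is the moduli space of cobordisms $W$ on $M$, trivialized near the bottom and the sides, for which the inclusions of the bottom and the top are equivariant homotopy equivalences. It is stabilized by bending $W\times D(V)$ into a U-shape and adding trivial pieces. The polar stabilization of \cite{GIMM1} is another form of the same construction; see \cite[\S1]{GIMM1}. The stable spaces for the manifolds $M\times G/H$, with the pullback maps between them, form the fixed point diagram of $\cH^\infty_G(M)$.

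\begin{prop}\label{prop:classical}
The diagram $G/H\mapsto\cH^\cU(N\times G/H)$ is equivalent to the fixed point diagram of $\cH^\infty_G(M)$. Thus $\Omega^\infty\Hgeo_G(M)\simeq\cH^\infty_G(M)$ as $G$-spaces.
\end{prop}

\begin{proof}
Let $\cH'(N)$ be the moduli space of pairs $(Z,f)$ of the following kind. The manifold with boundary $Z$ has a germ of an identification with $N\times(-\infty,0]$ outside compact sets, and $N\times\{-c\}\to Z$ is an equivalence for large $c$. The function $f\colon Z\to(-\infty,0]$ is a defining function for $\partial Z$ that equals $t$ outside a compact set; this is a contractible choice. We stabilize by
\[ Z_V=\{(z,v)\in Z\times V: f(z)+|v|^2\le0\}, \]
with the function $f+|v|^2$ and the identification $(x,s,v)\mapsto(x,v,s+|v|^2)$ at infinity.

Attaching $N\times(-\infty,-1]$ below a cobordism $W$ identifies the usual space with the union of those components of $\cH'(N)$ on which $\partial Z\to Z$ is also an equivalence. If we choose $f=-1$ on $W$ away from a collar of the top and the sides, then $Z_V$ is $W\times D(V)$ with trivial pieces attached and with $W\times S(V)$ in its top boundary. This is the U-shaped stabilization.

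If $\dim V^G\ge3$, then $\partial Z_V\to Z_V$ is $2$-connected on all fixed sets. It is then an equivalence, by Lefschetz duality with local coefficients on each fixed set. So the condition on the top boundary disappears in the colimit.

Next consider the forgetful map $\cH(N)\to\cH'(N)$, which commutes with stabilization. Its homotopy fiber at $Z_V$ is $\Emb_c(Z_V,N\times V\times\R)$. By uniqueness of tubular neighborhoods, this is the space of embeddings of $Z$ with a framing of the normal bundle by $V$, all standard outside a compact set. There are arbitrarily large compact sets $C$ for which $Z\setminus C\to Z$ is an equivalence. So $\Map_c(Z,N\times\R)$ and the spaces of framings are contractible. By Lemma~\ref{lem:gp}, the fiber becomes contractible in the colimit.

All these maps commute with pullback along coverings, so they give an equivalence of diagrams.
\end{proof}

\section{A cobordism model of the map $\Sigma^\infty_GX_+\to\bA_G(X)$}\label{sec:map}

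In this section we construct a natural sequence $\cH^\cU\to P\to A$ with a nullhomotopy of the composite, and we identify its second map with $\eta\colon Q\to A$.

\subsection{Cobordisms and cospans}

\begin{defn}
The category $\cC(N)$ has space of objects $\cP(N)$. A morphism $f_0\to f_1$ consists of a number $\ell\ge0$ and a smooth function $f(r,x,t)$ on $\R\times N\times\R$ with $0$ as a regular value. We require that $f=f_0$ for $r\le0$, that $f=f_1$ for $r\ge\ell$, and that $f-t$ be admissible on $[0,\ell]\times N\times\R$. Composition is concatenation in $r$.
\end{defn}

A path of objects can be appended to either end of a morphism, so the source and target map has the concordance lifting property. The nerve is therefore a Segal space with the expected mapping spaces, and we regard $\cC(N)$ as an $\infty$-category. It is based at the object $t$. Formula \eqref{eq:push}, with $r$ as an extra variable, makes it a functor on $\cM$.

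Let $\Cosp\cR(X)$ be the $\infty$-category of cospans in $\cR(X)$, and let $\cR^\st(X)$ be the colimit of $\cR(X)$ along the suspension functor. Suspension is an equivalence on $K$-theory \cite[Prop.~1.6.2]{Wal85}, so the $Q$-construction \cite{BR,RS1} gives a natural equivalence
\[ \Omega|\Cosp\cR^\st(X)|\simeq A(X), \]
under which the loop $0\to Y\leftarrow0$ represents the class of $Y$.

Taking domains defines a functor
\[ p\colon\cC(N)\longrightarrow\Cosp\cR(N),\qquad f\longmapsto(Z_{f_0}\to Z_f\leftarrow Z_{f_1}), \]
where $Z_f$ is taken over $0\le r\le\ell$. In more detail, a family of $m$ composable morphisms over a simplex gives a strict diagram of total spaces $Z_{ij}$, $0\le i\le j\le m$, whose squares are homotopy pushouts. Restriction to a face of the parameter simplex induces an equivalence of such diagrams. So we obtain a map of Segal spaces.

The functor $p$ is natural on $\cM$. By Lemma~\ref{lem:functor}, a morphism of $\cM$ gives a strict span of diagrams $Z_{ij}\leftarrow\widetilde Z_{ij}\to Z'_{ij}$ over $N\leftarrow\widetilde N\to N'$. Its left leg is a pullback, its right leg is a pushforward, and composition in $\cM$ corresponds to pullback of these spans. Such spans are exactly the cocartesian morphisms of the fibration over $\Span$ that defines the functoriality of $\cR$. We thus have a map of fibrations, which is the required natural transformation.

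The space $\cH((0,1)\times N)$ consists of endomorphisms of $t$, and $p$ sends it to the contractible space of zero objects. The natural morphism $N\to\R\times N\cong(0,1)\times N$ given by the function $u^2$ on $\R$ is an equivalence in $\Span$. So if we put $P=(\Omega|\cC|)^\cU$, Kan extension gives a sequence of functors on $\Span$
\begin{equation}\label{eq:seq}
\cH^\cU\longrightarrow P\longrightarrow A
\end{equation}
with a natural nullhomotopy of the composite.

\subsection{Scanning}
A \emph{local section} of a vector bundle $\zeta$ is an open subset $U$ of the base, with a section over $U$ whose zero set is compact. By the Pontryagin--Thom construction, the space of local sections is equivalent to the space of compactly supported sections of the sphere bundle $S^\zeta$.

Let $\Gamma_0(N)$ be the space of local sections $(U;\beta)$ of $T^*N$. Let $\Gamma(N)$ be the space of local sections $(U;a,b,\beta)$ of $\R\oplus\R\oplus T^*N$ over $N\times\R$. They are functors on $\cM$, where $(O,\pi,q)$ sends these elements to
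\begin{equation}\label{eq:gamma}
(\pi^{-1}U;\ \pi^*\beta+dq)\qquad\text{and}\qquad(\Pi^{-1}U;\ a\Pi+q,\ b\Pi,\ \Pi^*\beta+dq).
\end{equation}
In particular, stabilization acts as suspension by $V$.

For a morphism $f$ of $\cC(N)$ and $r\in\R$, define the following local section on the slice at $r$:
\[ J_rf=\Big(\{\partial_tf<0\};\ f,\ \partial_rf,\ \frac{d_Nf}{1-\partial_tf}\Big)\in\Gamma(N). \]
Its zero set is compact, because the set $\{f=0,\ \partial_tf\le0\}$ is compact and regularity excludes zeros with $\partial_tf=0$. The paths $r\mapsto J_rf$ define a functor from $\cC(N)$ to the Moore path category of $\Gamma(N)$, and hence a map $J\colon|\cC(N)|\to\Gamma(N)$. It is natural on $\cM$ by \eqref{eq:deriv}.

We use two theorems of Gromov on sheaves of spaces \cite[\S2.2.1, \S2.2.2]{Gro}. A sheaf is \emph{flexible} if restriction between compact sets is a Serre fibration, and \emph{microflexible} if it is a microfibration. The first theorem says that a microflexible sheaf on $\R\times\R^m$, invariant under the diffeomorphisms that commute with the projection to $\R^m$, restricts to a flexible sheaf on $0\times\R^m$. The second says that a map of flexible sheaves on $\R^m$ that is a weak equivalence on stalks is a weak equivalence on sections.

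\begin{prop}\label{prop:scan}
The map $J\colon|\cC(N)|\to\Gamma(N)$ is an equivalence.
\end{prop}

\begin{proof}
Put $E=N\times\R$. By convexity we may restrict to functions that equal $t$ outside a compact subset of $E$. Let $\Psi$ be the space of functions on $\R\times E$ that have $0$ as a regular value and equal $t$ outside a set that is proper over $\R$. Let $D_m$ be the space of tuples $(f;r_0<\dots<r_m)$ such that $f\in\Psi$ and $0$ is a regular value of each $f(r_i,-)$. Let $D'_m\subseteq D_m$ be the subspace where $f$ is independent of $r$ near each $r_i$. The maps
\[ \Psi\longleftarrow|D_\bullet|\longleftarrow|D'_\bullet|\longrightarrow|\cC(N)| \]
are equivalences by the argument of \cite[\S4]{GMTW}, which involves only the coordinate $r$. For the first, the allowed values of $r_i$ form a nonempty set by Sard's theorem, and being allowed is an open condition in families. For the second, precompose $f$ with a monotone function of $r$ that is constant near each $r_i$ and has no other critical values. The third restricts $f$ to $[r_0,r_m]$, and the rest of $f$ can be pushed off to $r=\pm\infty$. The path $J_rf$ is defined for all $r$, so under these equivalences $J$ becomes $J_0\colon\Psi\to\Gamma(N)$.

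Choose a proper invariant smooth map $\phi\colon E\to\R^m$ that separates orbits, for instance by embedding $E$ in a representation and using invariant polynomials. For $U\subseteq\R\times\R^m$, let $\Phi(U)$ be the space of invariant functions on $(\id\times\phi)^{-1}U$ whose $1$-jet is nowhere zero. This sheaf is microflexible, since the condition is open and we can use cutoff functions pulled back from $U$. Diffeomorphisms over $\R^m$ lift equivariantly to $\R\times E$, so they act on $\Phi$. Hence $\Phi$ is flexible on $0\times\R^m$.

The sheaf of invariant nowhere zero sections of the $1$-jet bundle is also flexible. At the image of $x\in E$, both stalks are equivalent to $(\R^2\oplus T^*_xE)^{G_x}\setminus0$. So taking jets is an equivalence over each compact set $C\subseteq E$ and, by flexibility, also relative to the boundary of $C$.

Shrinking the coordinate $r$ identifies $\Psi$ with its space of germs along $0\times E$. Letting $C$ grow, we conclude that $(f,\partial_rf,d_Nf,\partial_tf)$ gives an equivalence from $\Psi$ to the space of nowhere zero sections over $E$ that equal $(t,0,0,1)$ outside a compact set. Restricting such a section to the set where its last coordinate is negative amounts to collapsing a hemisphere in each fiber. So it is an equivalence to $\Gamma(N)$. Up to a positive factor in one coordinate, the composite is $J_0$.
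\end{proof}

\begin{thm}\label{thm:P}
There is an equivalence $Q\simeq P$ of functors on $\Span$ under which $P\to A$ is $\eta$.
\end{thm}

\begin{proof}
Send $(U;\beta)\in\Gamma_0(N)$ to the loop that is $(U\times\R;t,r-\frac12,\beta)$ for $0<r<1$ and has empty open set otherwise. This map $\Gamma_0\to\Omega\Gamma$ is natural by \eqref{eq:gamma}. It is a double suspension, so it becomes an equivalence after stabilization. With Proposition~\ref{prop:scan} we get $P\simeq\Gamma_0^\cU$. In particular $P$ is additive.

By Atiyah duality, $\Gamma_0^\cU(N)\simeq\Omega^\infty(\Sigma^\infty_GN_+)^G$. Let $1\in\Gamma_0(*)\simeq S^0$ be the non-basepoint. It corresponds to the transformation $\cM(*,N)\to\Gamma_0(N)$ sending $(O,q)$ to $(O;dq)$. This is the scanning map on the space of invariant finite subsets of $N$. After stabilization it is a group completion, by the equivariant approximation theorem \cite{RoSa,GM2}. So the transformation $Q\to\Gamma_0^\cU$ given by $1$ is an equivalence, and so is the one given by $-1$.

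Now let $e$ be an endomorphism of $t$ in $\cC(*)$ whose domain is the standard one together with a disjoint round disc in the $(r,t)$-plane. The loop $J_re$ has a single zero, at the bottom of the disc, and it is nondegenerate. So $e$ represents $\pm1$, and the transformation $Q\to P$ given by $e$ is an equivalence. Since $p(e)$ is the cospan $0\to S^0\leftarrow0$, the composite $Q\to P\to A$ is $\eta$.
\end{proof}

\section{The fiber of the map $\Sigma^\infty_GX_+\to\bA_G(X)$}\label{sec:fiber}

We now prove that \eqref{eq:seq} is a fiber sequence. Fix $N\in\cM$, put $\cC^\cU(N)=\colim_V\cC(N\times V)$, and consider
\[ p\colon\cC^\cU(N)\longrightarrow\Cosp\cR(N). \]
Any finite collection of morphisms is defined over some $N\times V$, which we rename $N$ without comment.

For a function $g$ on a vector space $U$, and an object or morphism $f$, we write
\[ f^g=f(\dots,t-g(u))+g(u). \]
In the coordinate $s=t-g(u)$ this is simply $f+g$, and we use both descriptions. Stabilization is $f_V=f+|v|^2$. We write $h_*(X)=\pi_*\cH^\cU(X)$, including $*=0$.

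\subsection{Realizing cospans}

\begin{prop}\label{prop:full}
The functor $p$ is essentially surjective, and it is surjective on the components of each mapping space.
\end{prop}

\begin{proof}
We first show that cells can be attached to domains. Let $Z=\{f\le0\}$ be the domain of an object or morphism, inside $E=N\times\R$ or $E=(0,\ell)\times N\times\R$. Put $D=G/H\times D^m$. A cell attachment over $N$ is represented by a smooth map $\beta\colon D\to E$ with $f\beta<0$ on $\partial D$. Choose an embedding $e\colon D\to S(V)$. Choose a defining function $\psi\ge0$ for $\partial D$ with $\psi>f\beta$ everywhere. Then
\[ \big(\beta,\ \sqrt{\psi-f\beta}\cdot e\big)\colon D\longrightarrow E\times V \]
is an embedding along which $f_V$ equals $\psi$. So it meets the domain of $f_V$ exactly in $\partial D$, and does so transversely. Adding a thin tubular neighborhood and rounding the corners gives a domain equivalent to $Z\cup_{\partial D}D$.

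Starting from $t$, this realizes every object of $\cR(N)$. Next, any two objects are joined by a morphism. Indeed, if $g(r)$ runs monotonically between $0$ and a large constant, without interior critical points, then $f_0^g$ joins $f_0$ to an object with standard domain, in either direction. The domain of this morphism deforms onto $Z_{f_0}$. Composing two of these gives a morphism $f_0\to f_1$ over the cospan $Z_{f_0}\to Z_{f_0}\cup_NZ_{f_1}\leftarrow Z_{f_1}$. Every other cospan with these ends is obtained from this one by attaching finitely many cells.
\end{proof}

\subsection{The fiber at a cobordism}
For a morphism $f\colon f_0\to f_1$, let $\cF(f)$ be the homotopy fiber of $p$ on the mapping space $\cC^\cU(N)(f_0,f_1)$, based at $f$. To compute it we need to realize homotopies by isotopies.

Let $\alpha,\beta,\gamma$ be smooth functions on a manifold $E$, with $0$ a regular value of $\alpha$. In $E\times V$ consider the sets
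\[ Y_V=\{\alpha+|v|^2\le0\},\qquad O_V=\{\beta+|v|^2<0\},\qquad E_V=\{\gamma+|v|^2<0\}. \]
We also allow $E_V=E\times V$. Assume that $Y_V$ and $O_V$ lie in $E_V$, and that $Y_V\subseteq O_V$ over the complement of a compact subset of $E$. Let $I_V$ be the space of compactly supported isotopies $\phi_\tau$ of $E_V$ with $\phi_0=\id$ and $\phi_1(Y_V)\subseteq O_V$. Let $L$ be the space of compactly supported homotopies in $E_0$ from the inclusion of $Y_0$ to a map into $O_0$.

\begin{lem}\label{lem:isotopy}
Restriction and projection give a map $I_V\to L$ whose connectivity tends to infinity with $V$.
\end{lem}

\begin{proof}
Let $I'_V\supseteq I_V$ be defined by the weaker condition $\phi_1(Y_0\times0)\subseteq O_V$. Given a compact family in $I'_V$, choose a compact $C\subseteq E$ away from which the isotopies are constant and $Y_V\subseteq O_V$. Let $\psi_s$ be the flow of $-\chi\,v\partial_v$, where $\chi\ge0$ has compact support in $E_V$ and equals $1$ on the part of $Y_V$ over $C$. For large $s$ the isotopies $\tau\mapsto\phi_\tau\psi_{s\tau}$ lie in $I_V$. Since $\psi_s(Y_V)\subseteq Y_V$, this deformation preserves $I_V$. Hence $I_V\simeq I'_V$.

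By isotopy extension, $I'_V$ is the homotopy fiber of $\Emb_c(Y_0,O_V)\to\Emb_c(Y_0,E_V)$. Likewise $L$ is the homotopy fiber of $\Map_c(Y_0,O_0)\to\Map_c(Y_0,E_0)$. Since $O_V\cong O_0\times V$ and $E_V\cong E_0\times V$, Lemma~\ref{lem:gp} applies.
\end{proof}

After a deformation we may assume that $\ell>0$ and that $f$ is independent of $r$ near $0$ and $\ell$. Choose $0<\delta<1$ so that $[-2\delta,2\delta]$ consists of regular values of $f$. Inside $E=(0,\ell)\times N\times\R$, put
\[ Z=\{f\le0\},\qquad F=\{f=0\},\qquad Z_-=\{f\le-\delta\},\qquad Z_+=\{f<\delta\}. \]
Let $\cP_0$ be the space of functions $f'$ on $E$ with $0$ as a regular value and $f'-f$ admissible. Rescaling $r$ shows that $\cP_0\simeq\cC(N)(f_0,f_1)$. Let $\cB(f)\subseteq\cP_0$ consist of those $f'$ for which $|f'-f|<\delta$ and the inclusion $Z_-\to Z_{f'}$ is an equivalence. Stabilization sends $\cB(f)$ to $\cB(f_V)$.

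\begin{prop}\label{prop:B}
There is an equivalence $\colim_V\cB(f_V)\simeq\cF(f)$.
\end{prop}

\begin{proof}
Define $\cP_1\subseteq\cP_0$ by $f'>f-\delta$, and $\cP_2\subseteq\cP_1$ by $|f'-f|<\delta$. By convexity, $\cP_0$ is the space of domains $Z'$ that agree with $Z$ outside a compact subset of $E$. The subspace $\cP_1$ is given by $Z'\subseteq Z_+$, and $\cP_2$ by the further condition $Z_-\subseteq\operatorname{int}Z'$.

For a map of $G$-spaces $X\to Y$, let $\Fac(X,Y)$ be the $\infty$-groupoid of its factorizations $X\to Z'\to Y$. Let $C\subseteq E$ run through large products of compact sets $[\epsilon,\ell-\epsilon]\times C_N\times[-c,c]$. The spaces $Z_-\setminus C$ and $Z\setminus C$ each consist of two cylindrical ends joined by a standard part equivalent to $N$. So they are all equivalent to $Z_\infty=Z_{f_0}\cup_NZ_{f_1}$. Taking domains and letting $C$ grow gives a diagram
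\[ \xymatrix{
\cP_2\ar[r]\ar[d]&\cP_1\ar[r]\ar[d]&\cP_0\ar[d]\\
\Fac(Z_-,Z_+)\ar[r]&\Fac(Z_\infty,Z_+)\ar[r]&\Fac(Z_\infty,E).
} \]
Since $E\simeq N$, the space of cospans from $Z_{f_0}$ to $Z_{f_1}$ is a union of components of $\Fac(Z_\infty,E)$, and the right vertical map is $p$. The diagram is compatible with stabilization, which changes the bottom row only by equivalences.

We claim that both squares become cartesian in the colimit. We compare horizontal homotopy fibers at a function $f'$ with domain $Z'$.

In the right square, isotopy extension identifies the upper fiber at stage $V$ with the space of compactly supported isotopies that move the stabilized $Z'$ into the stabilized $Z_+$. This is $I_V$ for $\alpha=f'$, $\beta=f-\delta$ and $E_V=E\times V$. The lower fiber is the space of homotopies of $Z'$ into $Z_+$ relative to $Z_\infty$, which is $L$.

In the left square, after inverting the isotopies, the upper fiber consists of the isotopies of the stabilized $Z_+$ that move the stabilized $Z_-$ into the interior of the stabilized $Z'$. This is $I_V$ for $\alpha=f+\delta$, $\beta=f'$ and $\gamma=f-\delta$. The lower fiber is the space of maps $Z_-\to Z'$ under $Z_\infty$ and over $Z_+$, which is again $L$. In both cases the comparison is the map of Lemma~\ref{lem:isotopy}, and the claim follows.

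The component of $\Fac(Z_-,Z_+)$ on which $Z_-\to Z'$ is an equivalence is contractible and contains $Z$. So its preimage, which is $\colim_V\cB(f_V)$, is the homotopy fiber of $p$ at $f$.
\end{proof}

Next we identify $\cB(f)$ with a space of $h$-cobordisms on $F$. Choose a vector field $\xi$ on $[0,\ell]\times N\times\R$ such that $\xi f=1$ on $f^{-1}[-2\delta,2\delta]$, $\xi r=0$ near the two ends, and $\xi=\partial_t$ outside a compact set. Its flow identifies $f^{-1}(-2\delta,2\delta)\subseteq E$ with $F\times(-2\delta,2\delta)$, with $f$ as the second coordinate.

Call $k\in\cH(F)$ \emph{$\delta$-small} if $k=t$ outside a compact subset of $F\times(-\frac\delta2,\frac\delta2)$ and $|k|<\frac\delta2$ on that subset. By convexity and rescaling, these elements form an equivalent subspace. For such $k$, let $j(k)$ equal $k$ on the bicollar and $f$ elsewhere. This defines
\[ j\colon\cH(F)\longrightarrow\cB(f), \]
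which is independent of $\xi$ and $\delta$ up to homotopy.

We record how $j$ behaves when we add a proper function $g\colon U\to\R$ that is bounded below. Assume that $[-2\delta,2\delta]$ also consists of regular values of $f+g$, and put $U_0=\{|g|<\delta\}$. There is an open embedding
\[ e\colon F\times U_0\longrightarrow(f+g)^{-1}(0),\qquad e(y,u)=((y,-g(u)),u). \]
The domains of $j(k)+g$ and $f+g$ differ only where $|f|$ and $|g|$ are both less than $\frac\delta2$. In that region we may use $\xi$ to construct the bicollar for $f+g$, and then $j(k)+g$ has the formula $k(y,t-g(u))+g(u)$. So, as an equality of domains,
\begin{equation}\label{eq:local}
j(k)+g=j\big(e_*(k^g|_{F\times U_0})\big).
\end{equation}

\begin{prop}\label{prop:theta}
Let $F_V=f_V^{-1}(0)$. There is a bijection $\theta_f\colon\pi_*\cF(f)\to h_*(Z)$ that sends $j_*x$, for $x\in\pi_*\cH(F_V)$, to the image of $x$ under the projection $F_V\to Z$. Under these bijections, composing $f$ with a morphism on either side corresponds to the inclusion of $Z$ into the domain of the composite.
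\end{prop}

\begin{proof}
The bicollar identifies $\cP_2$ with $\cP(F)$, up to equivalence. So $j$ is an inclusion of components. Suppose that $F\to Z$ is $2$-connected on all fixed sets. Write a domain in $\cB(f)$ as $Z_-\cup_FW$. On each fixed set, van Kampen's theorem shows that $F\to W$ is an equivalence of fundamental groupoids, and excision shows that it is a homology equivalence with all local coefficients. So $F\to W$ is an equivalence, and hence $j$ is an equivalence.

The map $F_V\to Z$ is $(\dim V^H-1)$-connected on $H$-fixed points. So the previous paragraph applies to $f_V$ for large $V$, and $\colim_VF_V\simeq Z$. By \eqref{eq:local}, stabilization on $\cB$ corresponds to the map $\cH(F_V)\to\cH(F_V\times V')\to\cH(F_{V\oplus V'})$ given by stabilization followed by an open embedding. We obtain
\[ \pi_*\cF(f)\cong\colim_V\pi_*\cH(F_V)\cong\colim_Vh_*(F_V)\cong h_*(Z). \]
The middle map is bijective because the transition maps factor through arbitrarily high stabilizations. The last is bijective by Proposition~\ref{prop:kan}.

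Finally, composing $j(k)$ with another morphism inserts the same $k$ into the bicollar of the larger hypersurface. This proves the last assertion.
\end{proof}

\begin{cor}\label{cor:conservative}
A morphism of $\cC^\cU(N)$ is invertible if its image under $p$ is. The functor $\cH^\cU$ is grouplike.
\end{cor}

\begin{proof}
If $p(f)$ is invertible, then both of its legs are equivalences. By Proposition~\ref{prop:theta}, applied at every base point, composition with $f$ is an equivalence on the fibers of $p$. These fibers are nonempty by Proposition~\ref{prop:full}. So composition with $f$ is an equivalence on mapping spaces, and $f$ is invertible.

The endomorphisms of $t$ that lie over the zero object therefore form a grouplike monoid. This space is $\cH^\cU((0,1)\times N)$. Composition in it is juxtaposition, which is the sum induced by the fold map.
\end{proof}

\subsection{Suspension}
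Let $w(u)=u^4-2u^2$. It has a local maximum at $0$ with value $0$, and minima at $\pm1$ with value $-1$. We want to define $\Sigma f=f^w$. For this, $1$ must be a regular value of $f$.

Let $B(f)$ be the set of points at which $df$ is a nonpositive multiple of $dt$. It contains all critical points. Let $\cC^\flat(N)\subseteq\cC(N)$ be the subcategory of functions with $f<1$ on $B(f)$.

\begin{lem}\label{lem:flat}
The inclusion $\cC^\flat(N)\to\cC(N)$ is an equivalence on each level of the nerve. Stabilization and $\Sigma$ define commuting functors from $\cC^\flat(N)$ to $\cC^\flat(N\times V)$ and $\cC^\flat(N\times\R)$.
\end{lem}

\begin{proof}
Let $\cC'(N)$ be the intermediate category in which $B(f)$ is compact over $0\le r\le\ell$. In a compact family we can replace $f$ by $t+\chi(t)(f-t)$, where $0\le\chi\le1$, $\chi=1$ up to and beyond a bound for $|f-t|$, and $\chi=0$ for large $t$. This function has the same domain, and it differs from $t$ with compact support. For large $t$, the linear homotopy to it mixes $df$ with $dt$, which creates no new points of $B$. So the homotopy preserves $\cC'(N)$, and $\cC'(N)\simeq\cC(N)$. The rescalings $\lambda f(r,x,t/\lambda)$, for $0<\lambda\le1$, preserve $\cC^\flat(N)$ and move any compact family in $\cC'(N)$ into it.

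By the calculation \eqref{eq:deriv}, $B(f^g)$ is the product of $B(f)$ with the critical set of $g$. The critical values of $|v|^2$ and $w$ are nonpositive, so the defining condition is preserved. Since $0$ and $1$ are regular values of $f$, the number $0$ is a regular value of $f+w$. The two functors commute because addition does.
\end{proof}

We therefore have a functor $\Sigma\colon\cC^\cU(N)\to\cC^\cU(N\times\R)$.

\begin{lem}\label{lem:susp}
The functor $\Sigma$ covers the suspension functor of $\Cosp\cR(N)$, and it induces an equivalence of classifying spaces.
\end{lem}

\begin{proof}
The domain of $f+w$ is the union of its halves $u\le0$ and $u\ge0$ along $Z_f\times0$. Moving $u$ to $\pm1$ deforms each half onto $\{f\le1\}$. This set is equivalent to $N$, because $f$ has no critical values in $[1,\infty)$. So we have a natural pushout square exhibiting $Z_{\Sigma f}$ as the suspension of $Z_f$.

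If $J_rf=(U;a,b,\beta)$, then in the coordinate $s=t-w$ we have $J_r\Sigma f=(U\times\R;a+w,b,\beta+dw)$. A zero with $u=\pm1$ would be a point of $B(f)$ at which $f=1$, so there are none. We may therefore restrict to $|u|<1$ and then deform $a+w$ to $a$. The result is the product of $J_rf$ with the local section $dw$ on $(-1,1)$, which has one zero, of degree $-1$. This is a suspension map up to sign, so it is an equivalence on $\Gamma^\cU$. Now apply Proposition~\ref{prop:scan}.
\end{proof}

It is classical that the upper and lower stabilizations of an $h$-cobordism differ by a sign; compare \cite{Vog}. Here is the version we need.

\begin{lem}\label{lem:sign}
If a family $k$ of $1$-small elements of $\cH(N)$ represents $x\in h_*(N)$, then $k^w$ represents $-x$ in $h_*(N\times\R)=h_*(N)$.
\end{lem}

\begin{proof}
We work with families of morphisms in $\cC^\cU(N)$. For a constant $c$ with $|c|\ge\frac12$, the object $k^c$ has the standard domain, so by convexity we identify it with $t$. If $g(r)$ is constant outside $[0,\ell]$ and has all its critical values in $\{0,\pm1\}$, then $k^g$ is a morphism. Monotone functions $g$ give morphisms
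\[ k^1\xrightarrow{\ a\ }k^0\xrightarrow{\ b\ }k^{-1},\qquad k^{-1}\xrightarrow{\ \bar b\ }k^0\xrightarrow{\ \bar a\ }k^1. \]
Cut off $u^2$ and $w$ at height $1$, which does not change the domains, and reparametrize $u$. We find that $x$ is represented by $\bar aa$, and that $k^w$ is homotopic to $(\bar a\bar b)(b\bar b)(ba)$.

The composite $ba$ is represented by a function $g$ running from $1$ to $-1$ with $g'<0$ in the interior. For such $g$, the function $k^g$ has $0$ as a regular value whether or not $k$ does. So the linear homotopy from $k$ to $t$ is a homotopy of morphisms, and their ends keep the standard domain. Thus $ba\simeq\id$, and in the same way $\bar a\bar b\simeq\id$.

The domains of $a$ and $\bar a$ deform onto $Z_k\simeq N$, so $a$ and $\bar a$ are invertible by Corollary~\ref{cor:conservative}. Therefore $k^w\simeq b\bar b\simeq a^{-1}\bar a^{-1}=(\bar aa)^{-1}$. Free homotopies suffice here, because $\cH^\cU(N)$ is a grouplike monoid.
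\end{proof}

\begin{prop}\label{prop:suspfiber}
Let $\iota\colon Z_f\to Z_{\Sigma f}$ be the inclusion at $u=0$. Under the bijections $\theta$, the map $\pi_*\cF(f)\to\pi_*\cF(\Sigma f)$ is $-\iota_*$.
\end{prop}

\begin{proof}
After stabilizing $f$, we may represent a given class by $j(k)$, where $k$ is a $\delta$-small family in $\cH(F)$ with class $x\in h_*(F)$. We choose $\delta$ small enough for both $f$ and $f+w$. The functions $j(k)$ lie in $\cC^\flat$, since they differ from $f$ only where they are less than $1$.

The set $U_0=\{|w|<\delta\}$ consists of three intervals, containing $-\sqrt2$, $0$ and $\sqrt2$. The restrictions of $k^w$ to these intervals are $h$-cobordisms, since their sum in $\cR(F)$ is the suspension of zero. By \eqref{eq:local}, $\theta_{\Sigma f}$ sends $\Sigma j(k)$ to the image of the class of $k^w|_{F\times U_0}$ under $e\colon F\times U_0\to Z_{\Sigma f}$.

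Since $F\times[-\sqrt2,\sqrt2]$ lies in $Z_{\Sigma f}$, the map $e$ is homotopic to the composite
\[ F\times U_0\subseteq F\times\R\longrightarrow F\subseteq Z_f\xrightarrow{\ \iota\ }Z_{\Sigma f}. \]
By Lemma~\ref{lem:sign} for the manifold $F$, the image of our class in $h_*(F)$ is $-x$.
\end{proof}

\subsection{The fiber sequence}
We need one formal fact.

\begin{lem}\label{lem:formal}
Let $p\colon\cC\to\cD$ be a functor of $\infty$-categories that is essentially surjective and surjective on components of mapping spaces. Suppose that composition with any morphism, on either side, induces equivalences on the homotopy fibers of $p$ on mapping spaces. Then for each object $c$ the following square is cartesian.
\[ \xymatrix{\cC(c,c)\ar[r]\ar[d]&\Omega_c|\cC|\ar[d]\\ \cD(pc,pc)\ar[r]&\Omega_{pc}|\cD|} \]
\end{lem}

\begin{proof}
Replace $p$ by a categorical fibration. The hypotheses imply that every morphism of $\cC$ is both $p$-cartesian and $p$-cocartesian, and that morphisms of $\cD$ lift with prescribed source or target. So $p$ is both a left and a right fibration \cite[\S2.4]{Lur}. The functor from $\cD$ to spaces that classifies it therefore inverts all morphisms, and factors through $|\cD|$. Its colimit is $|\cC|$, so $\cC\simeq\cD\times_{|\cD|}|\cC|$. Now take endomorphism spaces.
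\end{proof}

\begin{thm}\label{thm:main}
There is a fiber sequence $\cH^\cU\to Q\xrightarrow{\eta}A$ of additive functors on $\Span$. Consequently there is a fiber sequence of genuine $G$-spectra
\[ \Hgeo_G(X)\longrightarrow\Sigma^\infty_GX_+\longrightarrow\bA_G(X), \]
natural in $X\in\Span$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:P}, for the first statement it suffices to show that \eqref{eq:seq} is a fiber sequence at each $N\in\cM$. Let $\cC^\st$ be the colimit of the categories $\cC^\cU(N\times\R^m)$ along $\Sigma$. By Lemma~\ref{lem:susp} there is a functor
\[ p^\st\colon\cC^\st\longrightarrow\Cosp\cR^\st(N), \]
which induces $P(N)\to A(N)$ on loop spaces of classifying spaces. It satisfies the surjectivity hypotheses of Lemma~\ref{lem:formal} by Proposition~\ref{prop:full}.

Its homotopy fiber at a morphism $f$ is $\cF^\st(f)=\colim_m\cF(\Sigma^mf)$. By Proposition~\ref{prop:suspfiber}, $\pi_*\cF^\st(f)$ is the colimit of the groups $h_*(Z_{\Sigma^mf})$ along $-\iota_*$. The inclusion $\iota$ factors through one half of the suspension, so it is homotopic to the projection to $N$ followed by the section. Hence the projections to $N$, with signs $(-1)^m$, induce a bijection
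\[ \pi_*\cF^\st(f)\cong h_*(N). \]
By Proposition~\ref{prop:theta}, these bijections commute with composition on either side. As $f$ is arbitrary, the remaining hypothesis of Lemma~\ref{lem:formal} holds.

So the fiber of $P(N)\to A(N)$ is $\cF^\st(\id_t)$. Every point of $\cF(\id_t)=\cH^\cU((0,1)\times N)$ has domain equivalent to $N$. The same calculation therefore shows that $\cF(\id_t)\to\cF^\st(\id_t)$ is an equivalence. The resulting map from $\cH^\cU((0,1)\times N)$ to the fiber is the one given by \eqref{eq:seq}. This proves the first statement.

The map $\pi_0Q(X)\to\pi_0A(X)$ is onto, since each cell of a retractive space contributes the class of some $X\sqcup G/H$, up to sign. So the lift of our sequence to connective spectra is a fiber sequence of spectra. Evaluating it on the spaces $X\times S$ gives the second statement.
\end{proof}

Together with Proposition~\ref{prop:classical}, this proves part (1) of the Main Theorem.

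\begin{rem}\label{rem:BD}
Badzioch and Dorabia{\l}a \cite{BD} prove that the natural tom Dieck splittings identify $\eta$ on $H$-fixed points with the product of the maps $\Sigma^\infty(X^K_{hWK})_+\to\bA(X^K_{hWK})$. Here $K$ runs over the conjugacy classes of subgroups of $H$, and $WK=N_HK/K$. So taking fixed points in Theorem~\ref{thm:main}, and using its case $G=1$, recovers the product formulas of \cite{MM2} and \cite[Thm.~1.1]{GIMM2}.
\end{rem}

\section{The splitting of $\bA_G(X)$}\label{sec:split}

We finish by running Waldhausen's stabilization argument with representation spheres. Besides the result of \cite{BD} quoted in Remark~\ref{rem:BD}, it uses two nonequivariant facts \cite{Wal87,Goo1,Goo2}. Below, $c$ denotes an absolute constant. First, $A$-theory takes $d$-connected maps to $(d-c)$-connected maps. Second, for a based $(d-1)$-connected space $Y$, the map $\Sigma^\infty Y\to\bA(Y)/\bA(*)$ is $(2d-c)$-connected.

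\begin{thm}\label{thm:split}
The map $\Sigma^\infty_GX_+\to\bA_G(X)$ has a retraction of $G$-spectra that is natural for $G$-maps. Hence $\bA_G(X)\simeq\Sigma^\infty_GX_+\times\Wh_G(X)$, with $\Omega\Wh_G(X)\simeq\Hgeo_G(X)$.
\end{thm}

\begin{proof}
Let $T$ be an additive functor. Finite $G$-sets $S$ are self-dual, so $\bT(X)\wedge S_+\simeq\bT(X\times S)$, naturally in all three variables. Every $G$-space $Y'$ is the colimit of the orbits mapping to it, so we obtain assembly maps $\bT(X)\wedge Y'_+\to\bT(X\times Y')$. For a based $G$-space $Y$ put $\widetilde\bT(Y)=\bT(Y)/\bT(*)$. Passing to total cofibers gives maps $\widetilde\bT(Y)\wedge Y'\to\widetilde\bT(Y\wedge Y')$ for based $Y'$, and hence a natural map
\[ \bT(X)=\widetilde\bT(X_+)\longrightarrow\bT^S(X):=\colim_n\Omega^{n\rho}\,\widetilde\bT(X_+\wedge S^{n\rho}). \]
For $T=Q$ this is an equivalence. It therefore suffices to show that $\eta$ induces an equivalence $\bQ^S(X)\to\bA^S_G(X)$.

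Put $Y=X_+\wedge S^{n\rho}$, fix a subgroup $H$, and let $d=n[G:H]$. Then $Y^H$ is $(d-1)$-connected, and $Y^K$ is $(2d-1)$-connected for every proper subgroup $K<H$. Apply the splittings of Remark~\ref{rem:BD} to the homotopy groups of
\[ \widetilde\bQ(Y)^H\longrightarrow\widetilde\bA_G(Y)^H. \]
For $K<H$ the map $BWK\to Y^K_{hWK}$ is $(2d-1)$-connected, so both summands indexed by $K$ are $(2d-c)$-connected. On the summand indexed by $H$, the map is $(2d-c)$-connected by the second fact above. So the cofiber of $\widetilde\bQ(Y)\to\widetilde\bA_G(Y)$ has $(2n[G:H]-c)$-connected $H$-fixed points for every $H$.

A cell of $S^{n\rho}$ that is fixed by $H$ has dimension at most $n[G:H]$. After applying $\Omega^{n\rho}$, all fixed point spectra of this cofiber are therefore $(n-c)$-connected. The colimit over $n$ vanishes, which gives the retraction. The last assertion is Theorem~\ref{thm:main}.
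\end{proof}

\end{document}
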